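\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}
\newenvironment{rem}{\begin{remark}\rm }{\end{remark}}
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Failure of quasilocality for arbitrary\\ block-spin transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Keywords}: renormalization group, non-Gibbsian measures, layering transitions, almost quasilocality.

{\bf AMS classification}: 82B28 (primary), 60G60, 82B20 (secondary).

\begin{abstract}
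We prove that in dimension $d\ge3$ the low-temperature pathologies of real-space renormalization cannot be removed by a better choice of rule. Every rule that replaces each block of side $b\ge2$ by one Ising spin, and tells the two ground states apart, maps the low-temperature Ising model to a non-Gibbsian measure. The same holds on an open set of interactions, and for overlapping blocks and any finite alphabet once $b$ exceeds an explicit threshold. The obstruction is a layering transition of a hidden interface. We also show that, under deterministic block rules, the pure phases remain almost quasilocal.
\end{abstract}

\section{Introduction}

Real-space renormalization is meant to act on Hamiltonians. At a first-order transition the standard picture \cite{NN} requires a map that is defined along the coexistence line and drives it to a zero-temperature fixed point. Griffiths and Pearce \cite{GP} and Israel \cite{I} noticed that this map may not exist. Van Enter, Fern\'andez and Sokal \cite{EFS} proved that, for the low-temperature Ising model, it does not exist for decimations, Kadanoff transformations, averages over even blocks and some planar majority rules. More examples appeared in \cite{EFK,K}. Each of these proofs treats a specific transformation and starts from a block-spin configuration found by hand.

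One response has been to weaken the Gibbs property. Many renormalized measures are weakly Gibbsian \cite{BKL}. Fern\'andez, Le Ny and Redig \cite{FLR} showed that renormalized measures obey a specification-independent variational principle, and that decimated ones are almost quasilocal. Another response has been to renormalize contours \cite{GKK}, tensors \cite{KR} or inverse limits of finite systems \cite{Arz}. Neither settles whether the difficulty is intrinsic or comes from a poor choice of rule. It was suggested in \cite{EFS} that non-Gibbsianness may be the normal situation at low temperature, although even the majority rule in $d\ge3$ was left open there. On the other hand, the search for a Gibbsian rule was proposed in \cite{Sa}, and Kennedy \cite{K} found a planar candidate.

We show that in $d\ge3$ there is no such rule (Theorem \ref{main} and Corollary \ref{ising}). No symmetry, monotonicity or positivity is assumed. Overlapping blocks do not help: every local deterministic rule that separates the phases fails after finitely many iterations (Corollary \ref{iter}). As a complement, we extend almost quasilocality at low temperature from decimations to all deterministic block rules that separate the phases (Theorem \ref{almost}).

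The mechanism is a counting argument. A flat interface can cross a block at more heights than a block spin can record, so two heights have the same image. In $d\ge3$ these heights are distinct rigid states of the internal spins. We insert patterns that pull the interface up or down, and vary their density along words of bounded discrepancy. At some density the interface jumps. The resulting kink in the free energy is incompatible with quasilocality.

The use of a phase transition of the internal spins goes back to \cite{GP,I}. Our contour estimates follow \cite{HKZ,Z,BI}, and the discrepancy bound is Hecke's \cite{He}. Pirogov--Sinai theory for quasiperiodic interactions was developed in \cite{KPZ}; we prove the version we need.

\section{Basic definitions and notation}

\subsection{Gibbsianness and almost quasilocality}

Let $A$ be a finite alphabet and $\nu$ a probability measure on $A^{\Z^d}$. We write $\nu(\eta_\Lambda)$ for the probability of a cylinder. We call $\nu$ \emph{Gibbsian} if it is consistent with a translation-invariant, quasilocal, strictly positive specification. This covers all Gibbs measures of translation-invariant, uniformly convergent interactions \cite{EFS}. Conditional probabilities given finitely many spins are averages of values of the specification. Hence a Gibbsian $\nu$ has a constant $C_\nu$ and a function $\delta(r)\to0$ such that:
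\begin{itemize}
\item[(G1)] Changing one spin changes $\log\nu(\eta_\Lambda)$ by at most $C_\nu$.
\item[(G2)] If $\Lambda$ contains the cube of radius $r$ around that spin, the change is determined, up to $\delta(r)$, by the spins in this cube.
\end{itemize}

Let $\Lambda_n=[-n,n]^d\cap\Z^d$. A configuration $\eta$ is \emph{good} if, for each $a\in A$, the oscillation of
$\nu(\eta_0=a\,|\,\eta_{\Lambda_n\setminus\{0\}}\,\xi_{\Lambda\setminus\Lambda_n})$
over all finite $\Lambda\supset\Lambda_n$ and all $\xi$ tends to $0$ as $n\to\infty$. A translation-invariant $\nu$ is \emph{almost quasilocal} if $\nu$-almost every $\eta$ is good. This is the version of the notion that refers only to essential discontinuities; see \cite{MRV}.

\subsection{Interactions and transformations}

On $\{-1,1\}^{\Z^d}$ we consider the formal Hamiltonians
\begin{equation}\label{ham}
\beta\sum_{\langle y,y'\rangle}\mathbf 1[\sigma_y\ne\sigma_{y'}]\;+\;\sum_y W(\sigma_{y+\cdot})\,,
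\end{equation}
where $W$ depends on the spins in $[0,R)^d$. A nearest-neighbour bond with unequal spins is \emph{broken}. For $W=0$ this is the Ising model, with pure phases $\mu^\pm$.

\begin{definition}
A {\bf local transformation} with scale $b$, width $w\ge b$ and alphabet $A$ is a kernel
\[
T(\eta_\Lambda|\sigma)=\prod_{x\in\Lambda}t(\eta_x|\sigma_{B_x})\,,\qquad B_x=bx+\{0,\dots,w-1\}^d\,,
\]
where $t$ is any probability kernel. The sets $B_x$ are the {\bf windows}. If $w=b$, then $T$ is a {\bf block rule}.
\end{definition}

Symbols that $t$ never produces are removed from $A$. We call $\sigma$ and $\eta$ \emph{compatible} if all factors $t(\eta_x|\sigma_{B_x})$ are positive. Let $t(\cdot|\pm)$ be the output laws of the two constant windows, and $A_\pm$ their supports. We say that $T$ \emph{separates the phases} if $t(\cdot|+)\ne t(\cdot|-)$, and that $T$ is \emph{sharp} if $A_+\cap A_-=\emptyset$. For deterministic rules the two notions coincide.

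\subsection{Cluster expansions}

Two sites are \emph{adjacent} if their $\ell^\infty$ distance is $1$, and connectedness refers to this relation. We write $\partial V$ for the sites of $V$ adjacent to $V^c$. The \emph{hull} of a finite connected set is its union with the finite components of its complement. Its \emph{diameter} is the side of the smallest cube that contains it. We use two standard facts \cite{KP,FV}.

First, the sites adjacent to a finite connected set, within any one component of its complement, form a connected set. Second, consider a gas of finite connected sets, no two of which may touch, with activities $0\le\zeta(\gamma)\le e^{-\tau|\gamma|}$. The sets may carry exponentially many marks. If $\tau$ is large, the logarithm of the partition function is an absolutely convergent sum over clusters. The clusters with union $Q$ contribute at most $e^{-\tau|Q|/2}$ in total modulus.

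\section{Results}

\begin{theorem}\label{main}
Let $T$ be a local transformation that separates the phases. Assume that either
\begin{itemize}
\item[(a)] $T$ is sharp, $d\ge3$ and $b\ge|A|^{\lceil w/b\rceil}$, or
\item[(b)] $T$ is not sharp and $d\ge2$.
\end{itemize}
For each $R$ there exist $\beta_0,\eps_0>0$ with the following property. Let $\beta\ge\beta_0$, and let $\|W\|_\infty\le\eps_0\beta$ in case (a), or $\|W\|_\infty\le\eps_0$ in case (b). Then $\mu T$ is not Gibbsian, for any Gibbs measure $\mu$ of \eqref{ham}.
\end{theorem}

The renormalized Hamiltonian thus fails to exist on an open set of interactions around the low-temperature end of the coexistence line. For Ising block spins the condition on $b$ reads $b\ge2$.

\begin{corollary}\label{ising}
Let $d\ge3$. Let $T$ be any block rule with $b\ge2$ and two output values, deterministic or random, that separates the phases. At low enough temperature, neither $\mu^+T$ nor $\mu^-T$ is consistent with a quasilocal specification.
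\end{corollary}

This includes the majority rule for every block size in every dimension $d\ge3$, with any way of breaking ties within the block.

\begin{corollary}\label{iter}
Let $d\ge3$. Let $T$ be a deterministic local transformation with $A=\{-1,1\}$, $b\ge2$ and any width $w$, that separates the phases. If $b^n\ge2^w$, the conclusion of Theorem \ref{main}(a) holds for $T^n$.
\end{corollary}

The next result shows that, for sharp block rules, the loss of quasilocality is confined to a null set.

\begin{theorem}\label{almost}
Let $d\ge2$ and let $T$ be a sharp block rule. At low enough temperature, $\mu^+T$ and $\mu^-T$ are almost quasilocal.
\end{theorem}

For decimations this is known at all temperatures, by monotonicity \cite{FLR}. Weak Gibbsianness was obtained for a general class of rules in \cite{BKL}.

\begin{rem}
Hypotheses like those of Theorem \ref{main} are needed. A rule that ignores its input produces a product measure. A rule with $|A|=2^{b^d}$ can simply recode the block. The bound on $b$ serves only to find two flat interfaces with a common image.
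\end{rem}

\begin{rem}
Two questions are not settled here. First, as in \cite{EFS}, the threshold $\beta_0$ depends on $T$. We do not show that one threshold serves for all iterates. Second, sharp transformations in $d=2$ are not covered, and they may behave differently. On the triangular lattice the majority rule has a finite-range renormalized Hamiltonian at zero temperature \cite{K}.
\end{rem}

\section{Proofs}

\subsection{Proof of Theorem \ref{main}}

Put $\nu=\mu T$ and $r_0=\max(w,R)+1$. The geometric constants $M,J,K,L_1,\ell$ below are chosen in this order, and $\beta_0,\eps_0$ are chosen last. The letter $\tau$ denotes a number that can be made as large as we wish by this last choice. It may decrease from one estimate to the next. Likewise, $\eps$ can be made as small as we wish.

\paragraph{Step 1. Labels and pins.}
In case (a) put $D=d-1\ge2$ and $q=\lceil w/b\rceil$, and call the last coordinate the height. Let $\sigma^k$ be the flat interface equal to $+1$ at heights $\ge k$ and to $-1$ below. Fix $a_\pm\in A_\pm$.

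If $0\le k\le b$, the windows with $x_d\ge1$ see only pluses, and those with $x_d\le-q$ only minuses. So $\sigma^k$ is compatible with an image that depends only on $x_d$, equals $a_+$ for $x_d\ge1$, and equals $a_-$ for $x_d\le-q$. There are $|A|^q\le b$ such images and $b+1$ values of $k$. Hence one image, $p$, is compatible with two of the interfaces.

Let $\K$ be the set of all $k\in\Z$ for which $\sigma^k$ is compatible with $p$. Its elements are the \emph{labels}. It is finite by sharpness. Put $k^+=\max\K$ and $k^-=\min\K$, so that $k^-<k^+$.

We use three \emph{letters} $c\in\{0,+,-\}$. They stand for $p^0=p$ and for two images $p^\pm$, the \emph{pins}, which differ from $p$ at finitely many sites. Let $E_k(c)\in[0,\infty]$ be the least excess number of broken bonds among the finite modifications of $\sigma^k$ compatible with $p^c$. The label $k$ is \emph{feasible} for $c$ if $E_k(c)<\infty$. Note that $E_k(0)=0$.

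\begin{lemma}\label{pins}
The pins can be chosen so that $E_{k^\pm}(\pm)<E_k(\pm)$ for all $k\in\K\setminus\{k^\pm\}$.
\end{lemma}

\begin{proof}
We construct $p^+$; the other pin is symmetric. Choose $m$ with $k^*=k^-+mb>k^+$. Starting from $\sigma^{k^+}$, raise the interface to height $k^*$ over $[0,L)^D$. The result $\omega$ has excess $E^\circ=2DL^{D-1}(k^*-k^+)$. On windows lying over $[0,L)^D$, let $p^+$ be $p$ shifted up by $m$ rows. On the other windows that meet the modified region, take any symbol compatible with $\omega$. Elsewhere keep $p$. Then $E_{k^+}(+)\le E^\circ$.

Let $\sigma$ be a finite modification of $\sigma^k$, compatible with $p^+$, with excess at most $E^\circ$. Every column contains a broken vertical bond. So the excess counts the broken horizontal bonds and the additional vertical ones. Therefore all but $O(L^{D-1})$ of the vertical stacks of windows over $[0,L)^D$ carry a flat interface. Its height lies in $\K+mb$, so it is at least $k^*$.

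At each height in $[k,k^*)$, the minus spins thus form a finite set with at least $L^D-O(L^{D-1})$ points. By the isoperimetric inequality this set is bounded by at least $2DL^{D-1}-O(L^{D-2})$ broken bonds. For $k<k^+$ and $L$ large the total exceeds $E^\circ$, a contradiction.
\end{proof}

In case (b) put $D=d$ and $\K=\{k^+,k^-\}$, where $\sigma^{k^\pm}\equiv\pm1$. Let $p$ be constant, with value in $A_+\cap A_-$. If some $a$ lies in $A_+\setminus A_-$, obtain $p^+$ from $p$ by placing $a$ at the origin. Then $E_{k^+}(+)=0<E_{k^-}(+)$. Otherwise there is an $a$ with $t(a|+)>t(a|-)>0$. We then take $p^+\equiv a$, so that $E_k(+)=0$ for both labels. The pin $p^-$ is defined symmetrically.

In both cases, let $M$ exceed every finite $E_k(c)$ by at least $1$. Put $E^*_k(c)=\min(E_k(c),M)$ and $J=40(M+1)$.

\paragraph{Step 2. Test configurations and a Peierls estimate.}
Partition $\Z^d$ into cubic \emph{cells} of side $\ell\in8b\mathbb N$, one of them centred at the origin. From now on $x\in\Z^d$ denotes a cell. A bond, a term of $W$ or a window \emph{belongs} to the cell that contains its lowest corner.

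In case (a) fix a large even $H$. The cells at heights in $2H\Z$ form the \emph{direct layers}, and those at heights in $H+2H\Z$ the \emph{reversed layers}. An array of letters $s=(s_x)_{x\in\Z^D}$ defines an image $\eta^s$ as follows.
\begin{itemize}
\item In the cell $x$ of each direct layer, $\eta^s$ is the translate of $p^{s_x}$.
\item In each reversed layer it is the translate of a fixed image compatible with $-\sigma^0$, built like $p$.
\item Between the layers it is constant, equal to $a_+$ or $a_-$ so as to match. The corresponding spin value is the \emph{reference sign}.
\end{itemize}
A reversed layer has its own finite set of labels. It is treated exactly like a direct layer whose letters are all $0$, and we do not repeat the statements for it. In case (b) the whole lattice is one direct layer, and all references to $H$ are to be ignored.

Let $u_x(\sigma)$ be the product of the Boltzmann factors and the factors $t(\eta^s_\cdot|\sigma)$ that belong to $x$. It depends only on the spins in the $r_0$-neighbourhood $\hat x$ of $x$. Outside the layers, we divide $u_x$ by its value at the reference sign. In the layers of case (a), we multiply it by $e^{\beta\ell^D}$. When $u_x>0$ we then have
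\[
|\log u_x+\beta\,\mathcal E_x|\le\kappa:=C\ell^d(1+\|W\|_\infty)\,.
\]
Here $\mathcal E_x$ is the number of broken bonds belonging to $x$, reduced by $\ell^D$ in the layers of case (a). The ratio $\kappa/\beta$ is as small as we wish.

The \emph{core} of a layer cell is its central cube of side $\ell/2$. A layer cell is \emph{correct with label $k$} if $\sigma$ equals the translate of $\sigma^k$ on $\hat x$ outside the core. Any other cell is \emph{correct} if $\sigma$ has the reference sign on $\hat x$. Cells that are not correct are \emph{excited}. Adjacent correct layer cells have the same label.

Let $z_k(c)$ be the sum of $u_x$ over the core spins of a correct cell with label $k$ and letter $c$. It vanishes if $k$ is not feasible for $c$. Define
\[
\lambda_k(c)=\begin{cases}\log z_k(c)&\text{if $k$ is feasible for $c$,}\\ -\beta M&\text{otherwise,}\end{cases}
\qquad \Delta^\pm_k=\lambda_k(0)-\lambda_k(\pm)\,.
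\]
For $\ell$ large the optimal modifications fit in the core, so $\lambda_k(c)=-\beta E_k^*(c)+O(\kappa)$. Hence $|\lambda_k(c)|\le(M+1)\beta$, and
\begin{align}
\lambda_{k^\pm}(\pm)&\ge\lambda_k(\pm)+1&&\text{if }k\ne k^\pm,\label{gap}\\
\Delta_k^\pm&\ge\Delta_j^\pm+1&&\text{if $j$ is feasible for $\pm$ and $k$ is not.}\label{cap}
\end{align}
For a constant pin $p^+\equiv a$ in case (b), inequality \eqref{gap} holds for a different reason. The difference is $(\ell/b)^d\log[t(a|+)/t(a|-)]+O(\ell^d\|W\|_\infty)+o(1)$ as $\beta\to\infty$, and $\|W\|_\infty\le\eps_0$.

\begin{lemma}\label{peierls}
Let $\ell$ be large and $\sigma$ compatible with $\eta^s$. The labels of the correct cells extend to a function $h$ on all layer cells such that, for each finite component $\gamma$ of the excited set,
\[
\sum_{x\in\gamma}\mathcal E_x\;\ge\sum_{x\in\gamma\cap{\rm layers}}E^*_{h(x)}(s_x)\;+\;2^{-d-1}|\gamma|\;+\;J\,|\nabla h|_\gamma\,.
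\]
Here $|\nabla h|_\gamma$ counts the nearest-neighbour pairs of layer cells that meet $\gamma$ and have different labels.
\end{lemma}

\begin{proof}
Consider case (a). In each column of a layer cell, look at the vertical bonds with an end at a height of the core, and exempt the lowest broken one. All other broken bonds are \emph{defects}. Let $\tilde x$ be the $\ell/8$-neighbourhood of $x$. Defects belonging to a correct cell touch its core. So if $x\in\gamma$, every defect in $\tilde x$ belongs to a cell of $\gamma$.

Put $K=2^{d+1}(M+1+2DJ)$. An excited cell is \emph{heavy} if $\tilde x$ contains at least $K$ defects, and \emph{light} otherwise. Heavy layer cells get the label $k^+$. A light cell outside the layers has a defect in $\hat x$, since otherwise $\sigma$ would be constant there and the cell would be correct by sharpness.

Let $x$ be a light layer cell. A \emph{shell} is the difference of two cubes in $\tilde x$, concentric with $x$, with thickness at least $4r_0$ and inner radius at least $L_1$. We take $L_1$ much larger than the pins and the labels. We claim that on a shell without defects, $\sigma=\sigma^k$ for some $k\in\K$.

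The horizontal sections of the shell are connected because $D\ge2$. So $\sigma$ depends only on the height, and it changes sign at most once. The top face contains two disjoint windows, one above the other. One of them is constant, hence positive by sharpness. In the same way the bottom face contains a negative window. So $\sigma=\sigma^k$ on the shell. The side wall contains a stack of windows with image $p$, so $k\in\K$. This proves the claim.

Among $K$ disjoint shells inside the core, one has no defect. Let $h(x)$ be its label. Replace $\sigma$ by $\sigma^{h(x)}$ outside this shell. We get a finite modification compatible with $p^{s_x}$, so the outer cube of the shell contains at least $E_{h(x)}(s_x)$ defects. There is a further defect in $\tilde x$, not contained in that cube. Otherwise the claim would apply to the shell enlarged to the boundary of $\tilde x$, and $x$ would be correct.

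Each horizontal section of $\tilde x$ has fewer than $K$ broken bonds. By the isoperimetric inequality, all but $C(K)$ of its spins agree. If $L_1>C(K)$, their sign is that of $\sigma^{h(x)}$ at all heights of the shell. Since $\tilde x$ overlaps each adjacent layer cell in large sections, adjacent light or correct cells have the same label. So every pair counted in $|\nabla h|_\gamma$ contains a heavy cell.

A defect lies in at most $2^d$ of the sets $\tilde x$, and $\tilde x$ meets no core but its own. Hence the number $n_1$ of defects belonging to $\gamma$ satisfies
\[
n_1\ge\sum_{x\ \rm light,\ in\ a\ layer}E_{h(x)}(s_x)+2^{-d}\bigl(\#\{{\rm light}\}+K\,\#\{{\rm heavy}\}\bigr)\,.
\]
Finally $\sum_{x\in\gamma}\mathcal E_x=n_1-n_0$, where $n_0$ counts the columns in layer cells of $\gamma$ with no exempt bond. Such a column is constant, say positive, along the heights of the core. It then passes through at least $\ell/C$ disjoint windows of one stack with image $a_-$. Each of them contains a broken bond, and at most $w^D$ of these bonds are exempt. Thus $n_0\le Cn_1/\ell$, with $C$ independent of $\ell$. The lemma follows for $\ell$ large.

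In case (b) all broken bonds are defects and $n_0=0$. A shell without defects is constant. The same argument applies, with $\tilde x$ itself in place of its sections.
\end{proof}

For upper bounds we shall declare certain cells \emph{forced}. They count as excited and heavy whatever $\sigma$ is. Lemma \ref{peierls} then holds up to an additive constant for each forced cell.

\paragraph{Step 3. Contours.}
Let $\Lambda$ be a cube of $N^d$ cells. In case (a) we take it to be a union of an even number of \emph{slabs} of height $H$, each with a layer in the middle. Put $\mathcal Z_\Lambda(s)=\sum_\sigma\prod_{x\in\Lambda}u_x(\sigma)$. The DLR equations for $\mu$ give
\begin{equation}\label{dlr}
\log\nu(\eta^s_\Lambda)=\log\mathcal Z_\Lambda(s)+c_\Lambda+O(N^{d-1})\,,
\end{equation}
with $c_\Lambda$ independent of $s$. Constants in $O(N^{d-1})$ may depend on everything but $N$. For upper bounds on $\mathcal Z_\Lambda$ we force the cells of $\partial\Lambda$. For lower bounds we require them to be correct.

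Once the excited set and the labels of the correct cells are fixed, the sum over $\sigma$ factorizes. The factors come from the components of the excited set and from the cores of the correct cells. A component that meets neither the layers nor $\partial\Lambda$ is a \emph{bubble}. Its weight depends on neither the labels nor $s$, and is at most $e^{-\tau|\gamma|}$ by Lemma \ref{peierls}.

Let $Y$ be the union of the other components. Write $Q\sim Y$ if $Q$ meets or is adjacent to $Y$. By the cluster expansion, the sum over bubbles equals
\[
\Xi_\Lambda\exp\Bigl(-\sum_{Q\sim Y}\varphi(Q)\Bigr)\,,\qquad|\varphi(Q)|\le e^{-\tau|Q|}\,,
\]
where $\Xi_\Lambda$ does not depend on $s$. Here $Q$ runs over all finite connected sets of cells, and $\varphi(Q)=0$ if $Q$ is not a union of possible bubbles. Define
\[
\psi(Q)=e^{-\tau|Q|}\,\#\{y\in Y:Q\sim\{y\}\}-\varphi(Q)\mathbf 1[Q\sim Y]\;\ge\;0\,.
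\]
The exponential above equals $e^{-C|Y|}\prod_{Q\sim Y}\bigl(1+(e^{\psi(Q)}-1)\bigr)$, with $C\ge0$ independent of $\Lambda$ and $H$. We expand the product.

This writes $\mathcal Z_\Lambda/\Xi_\Lambda$ as a sum of nonnegative terms. A term specifies the spins on $Y$, the labels, and a family of sets $Q$. We group $Y$ and these sets into connected \emph{objects}. The \emph{size} of an object is the sum of the cardinalities of its constituents. The weight of a term factorizes over objects and correct layer cells. By Lemma \ref{peierls} it is at most
\begin{equation}\label{term}
\exp\Bigl\{\sum_{x\in{\rm layers}}\lambda_{h(x)}(s_x)-J\beta|\nabla h|-\tau\cdot{\rm size}+C_\beta\,\#\{{\rm forced}\}\Bigr\}\,,
\end{equation}
and the analogous bound holds for each factor. The number of objects of size $m$ through a given cell, spins included, is at most $C^m$ with $C$ independent of $\beta$. In case (b) there are no bubbles, and the objects are just the components of the excited set.

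Now consider one isolated layer, that is, $H=\infty$. Project the objects vertically onto it. A \emph{contour} $\Gamma$ is a component of the projection, together with the labels of the adjacent cells. These labels are constant on each component of the complement of $\Gamma$. Let $U$ be the hull of $\Gamma$, and $I_j$ the union of its finite complementary components with label $j$. Let $\rho(\Gamma)$ be the total weight of the families of objects that project onto $\Gamma$, including the factors $z$ of the correct cells in $\Gamma$. Non-adjacent contours with matching labels combine freely, and their weights multiply.

For finite $V\subset\Z^D$ define recursively
\[
Z_k(V)=\sum_{\{\Gamma_i\}}\ \prod_{x\in V\setminus\bigcup_iU_i}z_k(s_x)\ \prod_i\Bigl[\rho(\Gamma_i)\prod_jZ_j(I_j(\Gamma_i))\Bigr]\,.
\]
The sum runs over families of contours with exterior label $k$ whose hulls are at distance greater than $1$ from each other and from $V^c$. Define $\hat Z_k(V)$ by the same formula, with $e^{\lambda_k(s_x)}$ in place of $z_k(s_x)$ and with the factors $Z_j$ unchanged. Then $Z_k\le\hat Z_k$, with equality if $k$ is feasible for all letters of $s$.

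\paragraph{Step 4. Balanced words and their free energies.}
From now on, except in Step 6, $s_x$ depends only on $x_1$ and has period $n$. We regard $s$ as a word. If $\phi$ is a function of $r$ consecutive letters, let $\phi(i)$ be its value at position $i$, and $\bar\phi$ its mean over a period. The word is \emph{balanced} if
\begin{equation}\label{bal}
\Bigl|\sum_{i\in I}(\phi(i)-\bar\phi)\Bigr|\le18r^2\|\phi\|_\infty
\end{equation}
for all $r$, all $\phi$ and all intervals $I$. For $0\le m\le n$, let $s^m$ have the letter $+$ where $\lfloor(i+1)m/n\rfloor>\lfloor im/n\rfloor$, and $0$ elsewhere.

\begin{lemma}\label{words}
Every word obtained from $s^m$ by changing at most four letters per period is balanced. Moreover, $n|\bar\phi(s^{m+1})-\bar\phi(s^m)|\le2r^2\|\phi\|_\infty$.
\end{lemma}

\begin{proof}
Put $\alpha=m/n$. For $s^m$ we have $\phi(i)=\Phi(i\alpha)$. Here $\Phi(\theta)$ is the value of $\phi$ on the word coded by the increments of $\lfloor\theta+j\alpha\rfloor$, $0\le j\le r$. It is a right-continuous step function on the circle, with jumps only at the points $-j\alpha$. Hence
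\[
\Phi(\theta)=c+\sum_{j=0}^rc_j\{\theta+j\alpha\}\,,\qquad\sum_jc_j=0\,,\quad|c_j|\le2\|\phi\|_\infty\,.
\]
The sum of $\{(i+j)\alpha\}-\{i\alpha\}$ over an interval telescopes, and has modulus at most $j$. This gives \eqref{bal} with constant $2$, and $\bar\phi=c=\int\Phi$.

Four changes per period affect at most $4r$ values $\phi(i)$ per period. They add at most $16r\|\phi\|_\infty$ to the bound. Finally, raising $\alpha$ by $1/n$ changes $\Phi$ on a set of measure at most $r^2/n$.
\end{proof}

Let $s$ be balanced, and put $G_k(V)=\sum_{x\in V}(\lambda_k(s_x)-\bar\lambda_k)$. Let $\Gamma$ have exterior label $k$. In each term of $\rho(\Gamma)$, extend $h$ by the labels of the complementary components. There are at most $|\nabla h|$ maximal segments in direction $1$ on which $h$ has a constant value $j\ne k$. On each of them $|G_j-G_k|\le36(M+1)\beta\le J\beta$, by \eqref{bal}. So \eqref{term} gives
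\begin{equation}\label{rho}
\rho(\Gamma)\le\exp\Bigl\{G_k(U)-\sum_jG_j(I_j)+(\max_j\bar\lambda_j-\tau)|\Gamma|\Bigr\}\,.
\end{equation}
We keep this value of $\tau$ for the rest of the step.

Iterating its definition shows that $\hat Z_k(V)$ equals $\prod_{x\in V}e^{\lambda_k(s_x)}$ times the partition function of a gas of non-adjacent contours, with activities
\[
\zeta_k(\Gamma)=\frac{\rho(\Gamma)\prod_jZ_j(I_j)}{\hat Z_k(U\setminus\Gamma)\prod_{x\in\Gamma}e^{\lambda_k(s_x)}}\,.
\]
These depend only on the letters in $U$. Replace them by $\min(\zeta_k(\Gamma),e^{-\tau|\Gamma|/2})$, and call the result $Z'_k(V)$. Then $Z_k'(V)\le\hat Z_k(V)$.

The truncated gas has a convergent cluster expansion. Let $\phi_{k,r}$ be the sum over the clusters of diameter $r$ whose lexicographically first cell is the origin. It is a function of $2r+1$ consecutive letters, and $\|\phi_{k,r}\|_\infty\le e^{-\tau r/8}$. Define
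\[
\pi_k=\sum_r\bar\phi_{k,r}\,,\qquad f_k(s)=-\bar\lambda_k-\pi_k\,,\qquad f(s)=\min_kf_k(s)\,.
\]
Apply \eqref{bal} to each $\phi_{k,r}$ on the maximal segments of $V$. The clusters excluded by the boundary contribute at most $\eps|\partial V|$. Therefore
\begin{equation}\label{trunc}
\bigl|\log Z_k'(V)-G_k(V)+f_k|V|\bigr|\le\eps|\partial V|\,.
\end{equation}
Also $0\le\pi_k\le\eps$, so that $\max_j\bar\lambda_j\le-f$.

The next lemma is Zahradn\'\i k's estimate \cite{Z,BI}, with \eqref{rho} and \eqref{trunc} replacing translation invariance.

\begin{lemma}\label{zah}
For balanced $s$, every label $k$ and every finite $V$,
\[
\hat Z_k(V)\le\exp\{G_k(V)-f|V|+|\partial V|\}\,.
\]
If $f_k-f\ge2/m$ and only contours of diameter at most $m$ are allowed, the bound improves by a factor $e^{-|V|/m}$.
\end{lemma}

\begin{proof}
We use induction on $|V|$. Put $g=f_k-f$ and $\tau'=\tau-3^D-1$. For a contour in $V$, the induction hypothesis and \eqref{rho} give
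\begin{equation}\label{ind}
\rho(\Gamma)\prod_jZ_j(I_j)\le\exp\{G_k(U)-f|U|-(\tau'+1)|\Gamma|\}\,.
\end{equation}
With \eqref{trunc} this yields $\zeta_k(\Gamma)\le e^{g|U|-\tau'|\Gamma|}$.

Call $\Gamma$ \emph{big} if $g\diam\Gamma\ge1$. Since $|U|\le|\Gamma|\diam\Gamma$, the truncation affects only big contours. Fix the big external contours $\Gamma_i$, and put $V'=V\setminus\bigcup_iU_i$. The sum over the other external contours is at most $Z_k'(V')$. By \eqref{trunc} and \eqref{ind},
\begin{equation}\label{big}
\hat Z_k(V)\le e^{G_k(V)-f|V|+\eps|\partial V|}\sum_{\{\Gamma_i\}}e^{-g|V'|}\prod_ie^{-\tau'|\Gamma_i|}\,.
\end{equation}
If $g=0$ there are no big contours, and we are done.

Otherwise consider the translation-invariant gas of big contours with activities $e^{-\tau|\Gamma|/2}$. Its partition function $\Theta$ and pressure $\pi$ satisfy $|\log\Theta(V)-\pi|V||\le\eps|\partial V|$. Big contours have at least $\max(1,1/g)$ cells, so $\pi\le\min(\eps,g/2)$. Decomposing $\Theta(V)$ according to its external contours gives
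\[
e^{\pi|V|+\eps|\partial V|}\ge\sum_{\{\Gamma_i\}}\prod_ie^{-\tau|\Gamma_i|/2}\,\Theta(U_i\setminus\Gamma_i)\ge\sum_{\{\Gamma_i\}}\prod_ie^{\pi|U_i|-(\tau/2+1)|\Gamma_i|}\,.
\]
Hence the sum in \eqref{big} is at most $e^{\eps|\partial V|}\max\bigl(e^{-g|V'|/2}\prod_ie^{-|\Gamma_i|}\bigr)$. The maximum is at most $1$. Under the additional hypotheses it is at most $e^{-|V|/m}$.
\end{proof}

\paragraph{Step 5. Probabilities of the test configurations.}
Let $v$ be the number of cells of $\Lambda$ in direct layers. Let $0$ also denote the word whose letters are all $0$.

\begin{lemma}\label{prob}
Let $s$ be balanced, and let $k$ be feasible for all its letters. Then
\[
f(s)-o(1)\;\le\;f(0)-\frac1v\log\frac{\nu(\eta^s_\Lambda)}{\nu(\eta^0_\Lambda)}\;\le\;f_k(s)+o(1)
\]
as first $N\to\infty$ and then $H\to\infty$.
\end{lemma}

\begin{proof}
Let $f^{\rm rev}$ be the value of $f$ for a reversed layer, and $0$ in case (b). We show that
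\begin{equation}\label{two}
-f_k(s)-f^{\rm rev}-o(1)\le\frac1v\log\frac{\mathcal Z_\Lambda(s)}{\Xi_\Lambda}\le-f(s)-f^{\rm rev}+o(1)\,.
\end{equation}
For $s=0$ every label is feasible, so the two bounds can be made to coincide. The lemma then follows from \eqref{dlr}.

Call an object \emph{long} if it meets $\partial\Lambda$ or has size at least $H/4$, and \emph{short} otherwise. In case (b) only the first possibility counts. A short object lies in one slab, and has the same weight as for an isolated layer.

\emph{Lower bound.} Give the boundary cells the label $k$ in the direct layers, and a minimizing label in the reversed ones. Keep only short objects that stay away from $\partial\Lambda$. The layers then decouple. Each direct layer contributes a partition function $Z_k=\hat Z_k\ge Z_k'$, built from short objects only. As $H\to\infty$ its truncated activities converge to those of Step 4. By dominated convergence in the cluster expansion, its free energy converges to $f_k(s)$. The reversed layers are treated in the same way.

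\emph{Upper bound.} In each slab, project onto the layer the parts of all objects that lie in the slab. Let $P$ be the projection of the long ones. Call a component of the projection \emph{special} if its hull is within distance $1$ of $P$. Let $S$ be the union of $P$ and the special components.

The other components are contours whose hulls are at distance greater than $1$ from $S$. Erase them, giving their hulls the exterior label. Then $h$ is constant on each component $V$ of the complement of $S$ in the part of the layer inside $\Lambda$. Summing over the erased contours gives at most $\prod_VZ_{h(V)}(V)$, which we bound by Lemma \ref{zah}.

By \eqref{bal} on the maximal segments of constant label,
\[
\sum_x\bigl(\lambda_{h(x)}(s_x)-\bar\lambda_{h(x)}\bigr)\le J\beta|\nabla h|+O(N^{D-1})\,,
\]
where the sum is over the layer. On $S$ we use $\bar\lambda_{h(x)}\le-f$. With \eqref{term}, each layer therefore contributes at most
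\[
\exp\{-fN^D+3^D|S|+O(N^{D-1})\}\,.
\]
This is multiplied by $e^{-\tau\cdot{\rm size}}$ for each object that was not erased, and by $e^{C_\beta}$ for each forced cell.

Now fix the long objects. A special component surrounds or touches a cell within distance $1$ of $P$. The cells of $S\setminus P$ are covered by short objects. So the sum over these short objects and the labels is at most $e^{C|P|}$, with $C$ independent of $\beta$. This factor is absorbed by lowering $\tau$ for the long objects. Their sum is then at most $\exp\{N^de^{-H}+O(N^{d-1})\}$. Since $v=N^d/2H$, this proves \eqref{two}.
\end{proof}

From now on we assume that $\nu$ is Gibbsian. Call a label $k$ \emph{stable} if $f_k(0)=f(0)$.

\paragraph{Step 6. A stable label is feasible.}
This step is needed only for overlapping windows. For a block rule every label is feasible for every letter.

\begin{lemma}\label{feas}
For each of the letters $+$ and $-$, some stable label is feasible.
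\end{lemma}

\begin{proof}
Suppose that no stable label is feasible for $+$. Take $m$ large, so that in particular $f_k(0)-f(0)\ge2/m$ for all unstable $k$. Put $r=m^2$ and take $H>4m$. Let the array $s$ have the letter $+$ on $10r\Z^D$ and $0$ elsewhere. By (G1), the ratio $\nu(\eta_\Lambda^s)/\nu(\eta^0_\Lambda)$ is at least $e^{-C}$ per pin, with $C$ independent of $m$. We contradict this by repeating the upper bound of Lemma \ref{prob} for the word $0$, with the pin cells forced.

Let $\Box$ be the cube of radius $r$ around a pin in its layer. The \emph{mass} of a component of the projection is the number of cells of objects in the slab that project onto it. We specify for each pin which of the following two cases occurs, and add the pin cell to $P$.

(i) \emph{A component of mass greater than $m$ comes within distance $1$ of $\Box$.} Add to $P$ one of its cells at distance at most $1$ from $\Box$. There are at most $(3r)^D$ choices. Objects that are not erased then have at least $m$ cells within horizontal distance $4r$ of the pin. These cells are distinct for distinct pins. Lowering $\tau$ by $2$, we gain a factor $C(3r)^De^{-2m}$.

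(ii) \emph{There is no such component.} The components within distance $1$ of $\Box$ then have diameter at most $m$. The cells of $\Box$ outside their hulls share one label $k$. Consider the outermost of these hulls that contains the pin. Keep the excited components that meet the layer in this hull, fill its correct cells with their flat configurations, and extend by $\sigma^k$. This is a finite modification of $\sigma^k$ compatible with $p^+$. So $k$ is feasible, and hence unstable.

Add $\partial\Box$ to $P$, at a cost $e^{Cr^{D-1}}$. Each region $V\subset\Box$ outside the special hulls gains a factor $e^{-|V|/m}$, by the second part of Lemma \ref{zah}. The special hulls meeting $\Box$ satisfy $|U|\le m|\Gamma|$. So they gain $e^{-|U|/m}$ if we lower $\tau$ by $1$. The net factor is at most $\exp\{Cr^{D-1}-r^D/m\}$.

For $m$ large the two cases together give at most $e^{-m}$ per pin. By \eqref{two} for the word $0$,
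\[
\log\frac{\nu(\eta^s_\Lambda)}{\nu(\eta_\Lambda^0)}\le-m\,\#\{{\rm pins}\}+o(v)\,.
\]
The number of pins is proportional to $v$, so this is a contradiction for large $m$.
\end{proof}

\paragraph{Step 7. The kink.}
Put $F_k=nf_k$ and $F=nf$. We take $\eps<1/(30|\K|)$. The bounds on $\phi_{k,r}$ and Lemma \ref{words} give, uniformly in $n$:
\begin{itemize}
\item Changing one letter per period from $0$ to $\pm$ changes $F_k$ by $\Delta^\pm_k$, up to $\eps$.
\item Passing from $s^m$ to $s^{m+1}$ changes $F_k$ by $\Delta_k^+$, up to $\eps$.
\end{itemize}

Let $s'$ and $s''$ each differ from $s=s^m$ in at most two letters per period. Suppose that the two sets of changes are at distance at least $n/4$, and let $s'''$ carry both. By (G2), and by (G1) near $\partial\Lambda$,
\[
\frac nv\,\Bigl|\log\frac{\nu(\eta^s_\Lambda)\,\nu(\eta^{s'''}_\Lambda)}{\nu(\eta^{s'}_\Lambda)\,\nu(\eta^{s''}_\Lambda)}\Bigr|\le C\delta(n/8)+O(1/N)\,.
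\]
All four words are balanced. If $k$ is feasible for the letters of $s'$ and $j$ for those of $s''$, Lemma \ref{prob} yields
\begin{equation}\label{four}
F(s)+F(s''')\le F_k(s')+F_j(s'')+C\delta(n/8)\,.
\end{equation}
We show that this fails for large $n$.

\emph{Case 1: $k^+$ and $k^-$ are both stable.} Take $s=0$. Let $s'$ have one letter $+$ per period, and $s''$ one letter $-$, half a period away. Take $k=k^+$ and $j=k^-$. The right-hand side of \eqref{four} is at most
\[
2F(0)+\Delta^+_{k^+}+\Delta^-_{k^-}+2\eps+C\delta(n/8)\,.
\]
For large $n$ the minimum that defines $F(s''')$ is attained at a stable label $i$. The values $\lambda_i(0)$ of stable labels differ by at most $\eps$. So \eqref{gap} gives $\Delta_i^\pm\ge\Delta^\pm_{k^\pm}+1-\eps$ unless $i=k^\pm$. Since $i$ cannot equal both $k^+$ and $k^-$, the left-hand side is at least
\[
2F(0)+\Delta^+_{k^+}+\Delta^-_{k^-}+1-4\eps\,.
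\]
This is a contradiction.

\emph{Case 2: one of them is unstable.} The two letters play the same role, so we may assume it is $k^+$. Write $\Delta_k=\Delta_k^+$. By Lemma \ref{feas} some stable label $j_0$ is feasible for $+$. By \eqref{cap} and induction on $m$, every label $k$ that is not feasible has $F_k(s^m)\ge F_{j_0}(s^m)$. So $F(s^m)$ is attained at a feasible label $k(m)$.

There is a $\theta>0$, independent of $n$, such that $k(m)$ is stable for $m\le\theta n$ and equals $k^+$ for $m\ge(1-\theta)n$. The second assertion follows from \eqref{gap}, which also gives $\Delta_i-\Delta_{k^+}\ge1-\eps$ for stable $i$. Thus $\Delta_{k(m)}$ decreases by more than $1/2$ between these two ranges. It takes at most $|\K|$ values. Hence there is an $m$ with $\lfloor\theta n\rfloor\le m\le(1-\theta)n$ such that $j=k(m)$ and $k=k(m+1)$ satisfy
\[
\Delta:=\Delta_j-\Delta_k\ge\frac1{2|\K|}\,.
\]
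Take $s=s^m$. From $F_k(s^{m+1})\le F_j(s^{m+1})$ we get $F_k(s)\le F(s)+\Delta+2\eps$.

Every interval of length $C/\theta$ contains both letters of $s$. Obtain $s'$ by changing two letters per period from $0$ to $+$. Obtain $s''$ by changing two letters from $+$ to $0$, at distance at least $n/4$ from the first two. For each label the main contributions of the four changes cancel, so $F(s''')\ge F(s)-4\eps$. On the other hand,
\[
F_k(s')+F_j(s'')\le F_k(s)+F(s)-2\Delta+4\eps\le2F(s)-\Delta+6\eps\,.
\]
Now \eqref{four} gives $\Delta\le10\eps+C\delta(n/8)$, which is false for large $n$. So $\nu$ is not Gibbsian. \hfill$\square$

\subsection{Proof of Corollaries \ref{ising} and \ref{iter}}

A block rule with $|A|=2$ and $b\ge2$ that separates the phases satisfies (a) or (b). The measures $\mu^\pm T$ are translation invariant. Their single-site conditional probabilities are bounded below, because one block can be changed at bounded energy cost. A quasilocal specification for either measure would therefore be strictly positive and translation invariant. Theorem \ref{main} excludes this.

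In Corollary \ref{iter}, $T$ permutes the two constant configurations, so $T^n$ is deterministic and sharp. Its scale is $b^n$, and its width can be taken to be $wb^n$. So (a) holds when $b^n\ge2^w$. \hfill$\square$

\subsection{Proof of Theorem \ref{almost}}

Here connectedness refers to nearest neighbours in the image lattice. Let $\nu=\mu^\pm T$. A site is \emph{regular} for $\eta$ if the symbols at it and at its neighbours all lie in $A_+$, or all lie in $A_-$. Otherwise it is \emph{exceptional}. Near an exceptional site the original configuration has a broken bond.

Broken bonds are closed in the random-cluster representation. So $m$ given bonds are all broken with probability at most $(2e^{-\beta})^m$ \cite[Chapter 3]{Gr}. Fix a small $\eps>0$ and take $\beta$ large. A union bound and the Borel--Cantelli lemma show that $\nu$-almost every $\eta$ has the following property: every large enough connected set $S\ni0$ contains at most $\eps|S|$ exceptional sites. The property persists if we also count the origin and its neighbours as exceptional. We prove that such an $\eta$ is good.

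Condition on $\eta_{\Lambda_n\setminus\{0\}}$ and on the original spins outside the blocks of $\Lambda_n$. The blocks of $\Lambda_n$ then form a nearest-neighbour Markov field. The conditional probabilities in the definition of goodness are averages, over boundary conditions, of expectations of $t(a|\sigma_{B_0})$ in this field. Take two independent copies with arbitrary boundary conditions. By \cite{vdB}, the two expectations differ by at most the probability of a path of disagreeing blocks from $0$ to $\partial\Lambda_n$.

Let $\bar\sigma$ be identically $\pm1$ on the blocks with $\eta_x\in A_\pm$. On the other blocks let it be any configuration compatible with $\eta_x$. Call a block \emph{wrong} if at least one copy differs from $\bar\sigma$ there, or if it is the block at $0$. Let $S_j$ be the component of $0$ among the wrong blocks of $\Lambda_j$.

If a path of disagreement exists, then $|S_j|\ge j$ and $|S_j|\ge|S_{j-1}|+|S_j\cap\partial\Lambda_j|$ for all $j\le n$. Since $|S_n|\le(2n+1)^d$, for large $n$ some $j\in(n/2,n]$ satisfies $|S_j\cap\partial\Lambda_j|\le\eps|S_j|$.

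Fix such a $j$ and the value $S$ of $S_j$, and replace both copies by $\bar\sigma$ on $S$. Before the replacement, each regular block of $S$ contains a broken bond in one of the copies, by sharpness. Afterwards, a block of $S$ touches a broken bond only if it is exceptional or lies in $\partial\Lambda_j$. For $\eps$ small, the total number of broken bonds thus drops by at least $|S|/2$. The multiplicity of the replacement and the change in the factors $t$ are at most $C^{|S|}$. So $S_j=S$ has probability at most $(Ce^{-\beta/2})^{|S|}$.

Summing over $j$ and over connected $S\ni0$ with $|S|\ge n/2$ gives a bound that tends to $0$, uniformly in the boundary conditions. \hfill$\square$

\begin{thebibliography}{99}
\small
\bibitem{Arz} F. Arz, Pathology-free real-space renormalization group theory on an inverse limit space, arXiv:2609.18356.
\bibitem{vdB} J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, \emph{Commun. Math. Phys.} 152 (1993), 161--166.
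\bibitem{BI} C. Borgs and J. Z. Imbrie, A unified approach to phase diagrams in field theory and statistical mechanics, \emph{Commun. Math. Phys.} 123 (1989), 305--328.
\bibitem{BKL} J. Bricmont, A. Kupiainen and R. Lefevere, Renormalization group pathologies and the definition of Gibbs states, \emph{Commun. Math. Phys.} 194 (1998), 359--388.
\bibitem{EFK} A. C. D. van Enter, R. Fern\'andez and R. Koteck\'y, Pathological behavior of renormalization-group maps at high fields and above the transition temperature, \emph{J. Stat. Phys.} 79 (1995), 969--992.
\bibitem{EFS} A. C. D. van Enter, R. Fern\'andez and A. D. Sokal, Regularity properties and pathologies of position-space renormalization-group transformations, \emph{J. Stat. Phys.} 72 (1993), 879--1167.
\bibitem{FLR} R. Fern\'andez, A. Le Ny and F. Redig, Variational principle and almost quasilocality for renormalized measures, arXiv:math/0107081.
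\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017, Chapters 5 and 7.
\bibitem{GKK} K. Gaw\c{e}dzki, R. Koteck\'y and A. Kupiainen, Coarse-graining approach to first-order phase transitions, \emph{J. Stat. Phys.} 47 (1987), 701--724.
\bibitem{GP} R. B. Griffiths and P. A. Pearce, Mathematical properties of position-space renormalization-group transformations, \emph{J. Stat. Phys.} 20 (1979), 499--545.
\bibitem{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{He} E. Hecke, \"Uber analytische Funktionen und die Verteilung von Zahlen mod.\ eins, \emph{Abh. Math. Sem. Hamburg} 1 (1922), 54--76.
\bibitem{HKZ} P. Holick\'y, R. Koteck\'y and M. Zahradn\'\i k, Rigid interfaces for lattice models at low temperatures, \emph{J. Stat. Phys.} 50 (1988), 755--812.
\bibitem{I} R. B. Israel, Banach algebras and Kadanoff transformations, in \emph{Random Fields (Esztergom, 1979)}, North-Holland, 1981, 593--608.
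\bibitem{K} T. Kennedy, Majority rule at low temperatures on the square and triangular lattices, \emph{J. Stat. Phys.} 86 (1997), 1089--1107.
\bibitem{KR} T. Kennedy and S. Rychkov, Tensor renormalization group at low temperatures: discontinuity fixed point, \emph{Ann. Henri Poincar\'e} 25 (2024), 773--841.
\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Commun. Math. Phys.} 103 (1986), 491--498.
\bibitem{KPZ} F. Koukiou, D. Petritis and M. Zahradn\'\i k, Extension of the Pirogov--Sinai theory to a class of quasiperiodic interactions, \emph{Commun. Math. Phys.} 118 (1988), 365--383.
\bibitem{MRV} C. Maes, F. Redig and A. Van Moffaert, Almost Gibbsian versus weakly Gibbsian measures, \emph{Stochastic Process. Appl.} 79 (1999), 1--15.
\bibitem{NN} B. Nienhuis and M. Nauenberg, First-order phase transitions in renormalization-group theory, \emph{Phys. Rev. Lett.} 35 (1975), 477--479.
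\bibitem{Sa} J. Salas, Low-temperature series for renormalized operators: the ferromagnetic square-lattice Ising model, arXiv:hep-lat/9409015.
\bibitem{Z} M. Zahradn\'\i k, An alternate version of Pirogov--Sinai theory, \emph{Commun. Math. Phys.} 93 (1984), 559--581.
\end{thebibliography}

\end{document}
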